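\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\usepackage[margin=3cm]{geometry}
\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\GT}{\mathcal{GT}}
\newcommand{\Waf}{W_{\mathrm{aff}}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
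\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}

\begin{document}
\title{Gelfand--Tsetlin modules for the shift of argument subalgebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\g$ be any complex simple Lie algebra. The quantum shift of argument subalgebra $A_\mu\subset U(\g)$ is the usual replacement for the Gelfand--Tsetlin subalgebra of $U(\mathfrak{gl}_n)$. We find the composition factors of $U(\g)/U(\g)\m$, with their multiplicities, for every maximal ideal $\m\subset A_\mu$ that occurs as an eigenvalue in the integral category $\mathcal O$.

For each central character, only finitely many simple modules appear. They are indexed by pairs consisting of a Weyl group element and a weight of a representation of the Langlands dual group. Their multiplicities do not depend on $\m$. Both these multiplicities and the action of translation functors are computed by affine Kazhdan--Lusztig polynomials.
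\end{abstract}
\maketitle

\section{Introduction}

This paper studies an analogue of the category of integral Gelfand--Tsetlin modules for an arbitrary simple Lie algebra $\g$. We approach it from three sides: (1) representation theory, (2) the affine Hecke algebra, and (3) the geometry of bundles on $\mathbb P^1$.

We begin with representation theory. For $\mathfrak{gl}_n$, an integral block of Gelfand--Tsetlin modules is the Serre subcategory generated by the modules induced from integral characters of the Gelfand--Tsetlin subalgebra. Webster \cite{Web}, building on \cite{KTWWY}, relates this block to perverse sheaves on a space of quiver representations. This classifies its simple objects and identifies translation functors with convolution.

The Gelfand--Tsetlin subalgebra depends on the chain $\mathfrak{gl}_1\subset\dots\subset\mathfrak{gl}_n$. Its replacement in general type is the \textbf{shift of argument subalgebra} $A_\mu\subset U=U(\g)$ of Rybnikov \cite{Ryb1} and Feigin--Frenkel--Toledano Laredo \cite{FFTL}. This is a maximal commutative subalgebra attached to a regular element $\mu$ of a Cartan subalgebra $\mathfrak t$. It contains $\mathfrak t$ and the center of $U$, and in type A it degenerates to the Gelfand--Tsetlin subalgebra. Its eigenvectors in highest weight modules are the subject of the Bethe ansatz. We ask the basic question of Gelfand--Tsetlin theory: what are the composition factors of the universal module generated by such an eigenvector?

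\begin{definition}
A maximal ideal $\m\subset A_\mu$ is \textbf{integral} if it kills a nonzero vector in a Verma module $\Delta(\lambda)$ with $\lambda$ integral. We put $M_\m=U/U\m$.

For an integral weight $\eta$ with $\eta+\rho$ antidominant, $\GT_{\mu,\eta}$ is the Serre subcategory of $U$-modules generated by the $M_\m$, for all integral $\m$ with the central character of $\Delta(\eta)$.
\end{definition}

Every eigenvalue of $A_\mu$ on a finite-dimensional module, or on any module in the integral category $\mathcal O$, is integral. We impose no local finiteness condition.

The answer is expressed through the Langlands dual group $\check G$. Let $\omega_i$ be its fundamental weights, and let $\Pi(\lambda)$ be the \emph{set} of weights of its irreducible representation $V_\lambda$. For $w$ in the Weyl group $W$, put
\[\lambda_w=\sum_{i\,:\,s_iw>w}\omega_i .\]

\begin{itheorem}\label{A}
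Let $\g$ be simple and let $\mu\in\mathfrak t$ be regular. The simple objects $L_{w,\nu}$ of $\GT_{\mu,\eta}$ are in bijection with the pairs $(w,\nu)$ such that
\begin{enumerate}
\item $w\in W$ satisfies $ws>w$ for every simple reflection $s$ with $s\cdot\eta=\eta$, and
\item $\nu\in\Pi(\lambda_w)$.
\end{enumerate}
The module $L_{w,\lambda_w}$ is the simple highest weight module $L(w\cdot\eta)$. Every simple module with this central character that contains an eigenvector of $A_\mu$ with integral eigenvalue is one of the $L_{w,\nu}$.
\end{itheorem}

For regular $\eta$, the number of simple objects is $3$, $20$ and $254$ in types $A_1$, $A_2$ and $A_3$. It is $40$ in type $B_2$ and $132$ in type $G_2$.

The second side is the spherical module $\mathsf M$ of the affine Hecke algebra. It is free over the representation ring of $\check G$, with a Kazhdan--Lusztig basis indexed by $W$. From the action of $\Z[W]$ in this basis we define integers $r^\kappa_{w,w'}(h)$ and numbers $m_w$ in Definition \ref{def:m}.

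\begin{itheorem}\label{B}
The $m_w$ are positive integers, and $m_e=1$. For every integral $\m$ with the central character of $\Delta(\eta)$, the module $M_\m$ has finite length and
\[[M_\m:L_{w,\nu}]=m_w\]
for all pairs $(w,\nu)$ in Theorem \ref{A}.
\end{itheorem}

Thus a single integral eigenvalue already sees every simple object. The module $\mathsf M$ also governs translation functors.

\begin{itheorem}\label{C}
Let $\eta$ be regular. The category $\GT_{\mu,\eta}$ is stable under the projective functors that preserve its central character. Such a functor, with class $h\in\Z[W]$, sends $[L_{w,\nu}]$ to
\[\sum_{w',\kappa}r^\kappa_{w,w'}(h)\,[L_{w',\nu-\kappa}],\]
where $L_{w',\nu'}=0$ if $\nu'\notin\Pi(\lambda_{w'})$. Moreover, $L_{w,\nu}$ has the same annihilator as $L(w\cdot\eta)$.
\end{itheorem}

Geometry supplies the proofs. The flag variety is open in the stack of $G$-bundles on $\mathbb P^1$ with a flag at $0$ and a framing at $\infty$. The element $\mu$ defines an exponential twist of the D-modules on this stack. We construct simple twisted D-modules $S_{w,\nu}$ for \emph{all} weights $\nu$ of $\check G$, and find those that survive on the flag variety. The localization of $M_\m$ extends to the stack, where it is invariant under a lattice of intertwining functors. This invariance turns one highest weight constituent into a whole lattice of constituents. A count of irreducible components then shows that nothing else can occur.

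Let us explain the relation to earlier work. Twisted sheaves on this stack are the subject of Bezrukavnikov--Boixeda Alvarez--McBreen--Yun \cite{BBMY}, who use them to realize modules over the small quantum group. Proposition \ref{prop:sph} and Theorem \ref{thm:simple} are a D-module form of part of that picture, and we do not claim them as new. We prove them because we need explicit labels. The extension of $M_\m$ to the stack is a version of the Hecke eigensheaf of \cite{BD,FFTL}, and its lattice invariance comes from the intertwining functors for Verma modules at the critical level \cite{FG}. A different extension of Gelfand--Tsetlin modules to other types is studied in \cite{FK}. To our knowledge, Theorems \ref{A}--\ref{C} are new.

We treat only integral eigenvalues. We do not compute extensions between the $L_{w,\nu}$, and we do not claim that each $L_{w,\nu}$ itself contains an eigenvector.

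\section{The spherical Hecke module}

\subsection{Notation}
Let $G$ be the adjoint group of $\g$ and $B=TN$ a Borel subgroup. Let $X=G/B$, with Schubert varieties $X_w$, and put $d=\dim X$. We identify $\g$ with $\g^*$ by an invariant form. The coweight lattice $\Lambda$ is the weight lattice of $\check G$. We write $Q\subset\Lambda$ for the coroot lattice, $Q_+$ for the monoid spanned by the positive coroots, $\check\rho=\sum\omega_i$ and $\lambda^*=-w_0\lambda$.

Let $F=\C((t))$ and $K=G[[t]]$, and let $I\subset K$ be the preimage of $B$. We have the projection $\pi\colon\Fl=G(F)/I\to\Gr=G(F)/K$. Let $\cI_\lambda$ be the IC sheaf of the orbit $\Gr^\lambda=Kt^\lambda K/K$. By \cite{Lus}, the Euler characteristic of its stalk at $t^\kappa$ is $\pm\dim V_\lambda(\kappa)$.

For $x\in\Waf=W\ltimes Q$, let $j_{x!}$ and $j_{x*}$ be the standard and costandard perverse sheaves on $\Fl$. For a simple reflection $s$, let $B_s$ be its IC sheaf. Then $\cF*B_s=\pi_s^*\pi_{s*}\cF[1]$, where $\pi_s$ is the $\mathbb P^1$-fibration attached to $s$. On Grothendieck groups, $x$ acts on the right by convolution with $[j_{x!}]=[j_{x*}]$, so that $s=1+[B_s]$. We put $\sigma=\sum_{y\in W}y$.

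\subsection{Restricted sheaves}
Let $\cS_w$ be the IC sheaf of $Kt^{\lambda_w}wI/I\subset\Fl$. The element $w$ is the longest in its coset under the stabilizer of $\lambda_w$. So the restriction of $\cS_w$ to the fiber $t^{\lambda_w}K/I\cong X$ is a shift of $\IC(X_w)$. If $s\in W$ is simple and $ws<w$, then $\cS_w$ is pulled back along $\pi_s$. If $ws>w$, then $\cS_w*B_s$ is perverse. The sheaf $\cS_{w_0}$ is constant on $K/I$.

We use the geometric Steinberg theorem, transported from $I\backslash G(F)/K$ by inversion.

\begin{theorem}[{\cite[Thm.~1.3.5]{ABBGM}, \cite{AR}}]\label{thm:St}
The map $(\lambda,w)\mapsto\cI_\lambda*\cS_w$ is a bijection from pairs of a dominant $\lambda\in\Lambda$ and an element $w\in W$ to simple $K$-equivariant perverse sheaves on $\Fl$.
\end{theorem}

So the Grothendieck group $\mathsf M$ of these sheaves is free over $R(\check G)=\Z[\Lambda]^W$, with basis $[\cS_w]$.

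\begin{definition}\label{def:m}
For $h\in\Z[\Waf]$, write $[\cS_w]h=\sum_{w'}r_{w,w'}(h)[\cS_{w'}]$ with $r_{w,w'}(h)\in R(\check G)$. Let $r^\kappa_{w,w'}(h)$ be the coefficient of $e^\kappa$ in $r_{w,w'}(h)$. We put
\[m_w=\frac1{|W|}\sum_{\kappa\in\Lambda}r^\kappa_{e,w}(\sigma).\]
\end{definition}

These numbers are determined by the affine Kazhdan--Lusztig polynomials, which express the simple sheaves in terms of the standard ones.

Let $\cS_w^\vee$ be the IC sheaf of the inverse double coset, shifted so that $-*\cS_w^\vee$ is right adjoint to $-*\cS_w$.

\begin{lemma}\label{lem:pair}
The complex $\cS_{w'}*\cS_w^\vee$ is a direct sum of $\delta_{w,w'}$ copies of $\cI_0$ and of complexes $\cI_\lambda[-k]$ with $k>0$.
\end{lemma}
\begin{proof}
It is a sum of shifts of the $\cI_\lambda$ by the decomposition theorem. By adjunction,
\[\Hom^k(\cI_\lambda,\cS_{w'}*\cS_w^\vee)=\Hom^k(\cI_\lambda*\cS_w,\cS_{w'}).\]
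By Theorem \ref{thm:St}, this vanishes for $k<0$. For $k=0$ it is $\C$ if $(\lambda,w)=(0,w')$, and zero otherwise.
\end{proof}

\subsection{A central sheaf}\label{sec:Z}
For $\kappa\in Q$, define invertible sheaves $J_\kappa$ on $\Fl$ by $J_\kappa=j_{t^\kappa!}$ for $\kappa$ dominant and $J_{\kappa+\kappa'}=J_\kappa*J_{\kappa'}$. Let $Z$ be the central sheaf \cite{Gai} attached to the adjoint representation $\check\g$ of $\check G$. It has the following properties.
\begin{enumerate}
\item[(Z1)] The functor $-*Z$ is self-adjoint.
\item[(Z2)] If $\cS$ is a $K$-equivariant perverse sheaf on $\Fl$, then $\cS*Z\cong\cI_{\check\g}*\cS$, where $\cI_{\check\g}$ is the spherical sheaf of $\check\g$.
\item[(Z3)] The sheaf $Z$ has a finite filtration whose graded pieces are among the $J_\kappa$.
\end{enumerate}
The first two hold because the central functor is monoidal and central, and $\pi_*Z=\cI_{\check\g}$. The third is \cite[Thm.~4]{AB}, up to Verdier duality, which preserves $Z$.

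\section{The geometry of bundles and exponential sheaves}

\subsection{Twisted D-modules}
Let $K^-$ be the kernel of evaluation $G[t^{-1}]\to G$ at $t=\infty$. It has the additive character
\[\psi(1+xt^{-1}+\cdots)=(\mu,x).\]
The stacks $K^-\backslash\Gr$ and $K^-\backslash\Fl$ classify $G$-bundles on $\mathbb P^1$ framed at $\infty$, with a flag at $0$ in the second case. Each quasi-compact open substack is the quotient of a smooth variety by a unipotent quotient of the first congruence subgroup at $\infty$.

We work with complexes of D-modules on these stacks that are equivariant against the exponential $e^\psi$. Their pullbacks to $\Gr$ and $\Fl$ are $(K^-,\psi)$-equivariant, and the Hecke categories act on them by right convolution. For holonomic complexes we use the language and normalizations of constructible sheaves. In particular, \emph{perverse} means holonomic and concentrated in degree $0$.

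Let $\cY$ be the neutral component of $K^-\backslash\Fl$. The trivial bundles form an open substack $j\colon X\to\cY$. Its complement is the theta divisor, so $j$ is affine.

We use four standard facts about holonomic D-modules, none of which needs regular singularities.
\begin{enumerate}
\item[(S1)] The direct image of a semisimple module along a projective map is a sum of shifts of simple modules, and satisfies relative hard Lefschetz \cite{Moc}.
\item[(S2)] On an affine variety, $R\Gamma_c$ of a perverse object lies in degrees $\geq0$.
\item[(S3)] If $\mathbb G_m$ contracts an affine variety to a point, then the stalk of an equivariant complex at that point is its $R\Gamma$ \cite{DG}.
\item[(S4)] For a $T$-equivariant complex on a variety with finitely many fixed points, the Euler characteristic of $R\Gamma_c$ is the sum of the Euler characteristics of the stalks at those points.
\end{enumerate}

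We also use the transversal slices $(K^-t^\nu K/K)\cap\overline{\Gr^\lambda}$. Such a slice is affine. It is nonempty exactly when $\nu\in\Pi(\lambda)$, and it is the point $t^\nu$ when $\nu\in W\lambda$.

Finally, suppose that $x$ lies in both $N(F)t^{-\beta}K$ and $G[t^{-1}]t^\nu K$. Then for every dominant weight $\omega$ of $G$,
\begin{equation}\label{eq:HN}
\langle\omega,\beta\rangle\leq\max_{y\in W}\langle y\omega,-\nu\rangle .
\end{equation}
Indeed, let $v$ be a highest weight vector of weight $\omega$. The first description of $x$ shows that $x^{-1}v$ has valuation $\langle\omega,\beta\rangle$. The second bounds this valuation by the right side, since a nonzero polynomial in $t^{-1}$ has valuation at most $0$.

\subsection{The affine Grassmannian}

\begin{lemma}\label{lem:orbits}
A $K^-$-orbit in $\Gr$ supports a nonzero $(K^-,\psi)$-equivariant object exactly when it contains a point $t^\nu$ with $\nu\in\Lambda$.
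\end{lemma}
\begin{proof}
Each orbit contains a point $gt^\lambda$ with $g\in G$ and $\lambda$ dominant. Here $g$ is unique modulo the parabolic subgroup $P^-_\lambda$ that fixes $t^\lambda$. The stabilizer of this point is connected and unipotent. Its Lie algebra is $\Ad g$ applied to the span of the $\g_\alpha t^n$ with $\langle\alpha,\lambda\rangle\leq n\leq-1$. This is killed by $\psi$ exactly when $\mu\in\Ad g(\mathfrak p_\lambda^-)$. As $\mu$ is regular, that means that $gP_\lambda^-$ is fixed by $T$.
\end{proof}

Let $c_\nu$ be the dimension of the stabilizer of $t^\nu$. Let $E_\nu$ be the intermediate extension of $e^\psi$ from the orbit of $t^\nu$. These are all the simple perverse objects on $K^-\backslash\Gr$. The stalk of $E_\nu$ at $t^\nu$ is $\C[-c_\nu]$, and its stalk at any other $t^{\nu'}$ lies in degrees $<c_{\nu'}$. We call $E_\nu$ \textbf{clean} if its stalks and costalks vanish off its own orbit.

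\begin{lemma}\label{lem:clean}
The object $E_0$ is clean.
\end{lemma}
\begin{proof}
We must show that the $*$-extension of $e^\psi$ from the open orbit has zero stalk at $t^\nu$ for $0\neq\nu\in Q$. This statement does not involve $B$, so we may assume that $\nu$ is dominant.

The affine space $\mathbb S=N[[t]]t^\nu K/K$ maps smoothly to $K^-\backslash\Gr$, and a cocharacter of $T$ contracts it to $t^\nu$. By (S3), the stalk is $R\Gamma(\mathcal Z^\nu_\circ,e^\psi)$, where $\mathcal Z^\nu_\circ=\mathbb S\cap(K^-K/K)$.

Sending $\gamma K$, for $\gamma\in K^-$, to the map $t\mapsto\gamma(t)^{-1}B$ identifies $\mathcal Z^\nu_\circ$ with the space of based maps $\mathbb P^1\to X$ of degree $\nu$. Indeed, a based map lifts away from $0$ to some $\gamma\in K^-$, which is unique up to $K^-\cap N(F)$. It has degree $\nu$ exactly when $\gamma\in N(F)t^\nu K$, and $N(F)t^\nu K/K\cong(K^-\cap N(F))\times\mathbb S$.

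Let $\mathcal Z^\nu\supset\mathcal Z^\nu_\circ$ be the zastava space, and let $p\colon\mathcal Z^\nu\to\mathbb A^\nu$ be its map to colored divisors. Let $v$ be the highest weight vector of the $i$th fundamental representation of $\g$. The $v$-coefficient of $\gamma^{-1}v$, times a power of $t$, is the monic polynomial that defines the $i$th color of the divisor. Reading off its subleading coefficient, we find that
\[\psi=\sum_k(\mu,\beta_k)z_k\qquad\text{on the fiber over the divisor }\sum_k\beta_kz_k.\]

For $0\neq\beta\in Q_+$, call a complex on $\mathbb A^\beta$ \emph{elementary} if it is a sum of shifted direct images of constant sheaves along addition maps
\[\prod_{\alpha>0}(\mathbb A^1)^{(n_\alpha)}\to\mathbb A^\beta,\qquad\sum n_\alpha\alpha^\vee=\beta.\]
Since $(\mu,\alpha^\vee)\neq0$, the function $\psi$ is a nonzero linear function on the affine space on the left. So an elementary complex tensored with $e^\psi$ has zero $R\Gamma_c$.

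By \cite[\S\S4--5]{BFGM}, the complex $p_!\IC(\mathcal Z^\nu)$ is elementary. By the same reference, the restriction of $\IC(\mathcal Z^\nu)$ to each boundary stratum $\mathcal Z_\circ^{\nu-\beta}\times\mathbb A^\beta$ is the external product of a constant sheaf and an elementary complex. Hence $\IC(\mathcal Z^\nu)\otimes e^\psi$ has zero $R\Gamma_c$ on $\mathcal Z^\nu$ and on every boundary stratum. It follows that $R\Gamma_c(\mathcal Z^\nu_\circ,e^\psi)=0$. Applying this to $-\mu$ and dualizing finishes the proof.
\end{proof}

\begin{proposition}\label{prop:sph}
All $E_\nu$ are clean, and
\[E_\nu*\cI_\lambda\cong\bigoplus_\kappa E_{\nu+\kappa}^{\oplus\dim V_\lambda(\kappa)}.\]
\end{proposition}
\begin{proof}
By Lemma \ref{lem:clean}, the stalk of $E_0*\cI_\lambda$ at $t^\nu$ is the compactly supported cohomology of $\IC\otimes e^\psi$ on
\[Y=\{\gamma\in K^-\mid\gamma^{-1}t^\nu\in\overline{\Gr^\lambda}\}.\]
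This variety is open in $t^\nu\overline{\Gr^{\lambda^*}}$, so the integrand is perverse. It is also a torsor under the stabilizer of $t^\nu$ over the affine slice $(K^-t^\nu K/K)\cap\overline{\Gr^\lambda}$. The integrand descends to the slice, because $\psi$ vanishes on the stabilizer. By (S2), the stalk lies in degrees $\geq c_\nu$.

By (S1), on any quasi-compact open substack $E_0*\cI_\lambda$ is a sum of shifts $E_\nu[k]$, symmetric under $k\mapsto-k$. The bound on stalks excludes $k>0$, so all $k$ are zero. The same bound forces each summand to have zero stalks off its own orbit. Applying this to $-\mu$ and dualizing, the costalks vanish too. So $E_0*\cI_\lambda$ is a sum of clean objects $E_\nu$.

The only $T$-fixed point of $Y$ is $\gamma=1$. By (S4), the multiplicity of $E_\nu$ is therefore $\dim V_\lambda(\nu)$. In particular, every $E_\nu$ is a summand of some $E_0*\cI_{\lambda'}$, and so is clean.

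It follows that $E_\nu*\cI_\lambda$ is a summand of $E_0*(\cI_{\lambda'}*\cI_\lambda)$, and hence a sum of objects $E_{\nu'}$. Its stalk at $t^{\nu+\kappa}$ is an integral over a subvariety of the orbit of $t^\nu$, whose only fixed point is $t^\nu$. Now (S4) gives the multiplicity $\dim V_\lambda(\kappa)$.
\end{proof}

Since the $E_\nu$ are clean and the stabilizers are unipotent, $\Hom^\bullet(E_\nu,E_{\nu'})$ is $\C$ in degree $0$ if $\nu=\nu'$, and is zero otherwise.

\subsection{Simple objects and restriction to the flag variety}

\begin{theorem}\label{thm:simple}
The objects $S_{w,\nu}=E_{-\nu}*\cS_w$, for $w\in W$ and $\nu\in\Lambda$, are simple, perverse and pairwise non-isomorphic. For $h\in\Z[\Waf]$, we have
\begin{equation}\label{eq:action}
[S_{w,\nu}]h=\sum_{w',\kappa}r^\kappa_{w,w'}(h)[S_{w',\nu-\kappa}],\qquad
S_{w,\nu}*Z\cong\bigoplus_\kappa S_{w,\nu-\kappa}^{\oplus\dim\check\g(\kappa)}.
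\end{equation}
\end{theorem}
\begin{proof}
By cleanness, each $S_{w,\nu}$ is extended by zero from a quasi-compact open substack, so we may argue on such a substack. We have
\[\Hom^\bullet(S_{w,\nu},S_{w',\nu'})=\Hom^\bullet(E_{-\nu},E_{-\nu'}*\cS_{w'}*\cS_w^\vee).\]
By Lemma \ref{lem:pair} and Proposition \ref{prop:sph}, the degree $0$ part is $\C$ if $(w,\nu)=(w',\nu')$, and is zero otherwise. By (S1), the object $S_{w,\nu}$ is therefore a shift of a simple perverse object, and hard Lefschetz forces the shift to be zero. The formulas follow from Proposition \ref{prop:sph} and (Z2).
\end{proof}

The object $S_{w,\nu}$ lies on $\cY$ exactly when $\nu\in\lambda_w+Q$. From now on we consider only these $\nu$.

\begin{proposition}\label{prop:res}
The restriction $j^*S_{w,\nu}$ is nonzero exactly when $\nu\in\Pi(\lambda_w)$. In that case:
\begin{enumerate}
\item it is simple, and it determines $(w,\nu)$;
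\item it is pulled back along $\pi_s$, for a simple $s\in W$, exactly when $ws<w$;
\item if $\nu=y\lambda_w$ with $y\in W$, it is the translate by $y$ of $\IC(X_w)$.
\end{enumerate}
\end{proposition}
\begin{proof}
The stalk of $S_{w,\nu}$ at a point of $X$ is an integral over the slice $(K^-t^{-\nu}K/K)\cap\overline{\Gr^{\lambda_w^*}}$. This slice is empty unless $\nu\in\Pi(\lambda_w)$. If $\nu=y\lambda_w$, it is the point $t^{-\nu}$. Then $j^*S_{w,\nu}$ is a shift of the restriction of $\cS_w$ to $t^\nu K/I$, which gives (3).

Conversely, let $\nu\in\Pi(\lambda_w)$. The semisimple complex $\pi_*\cS_w$ is supported on $\overline{\Gr^{\lambda_w}}$. Its stalk at $t^{\lambda_w}$ is a shift of the intersection cohomology of $X_w$. So it has a shift of $\cI_{\lambda_w}$ as a summand. By Proposition \ref{prop:sph}, the complex $\pi_*S_{w,\nu}$ then has a shift of $E_0$ as a summand. Its stalk at the open orbit is $R\Gamma(X,j^*S_{w,\nu})$, which is therefore nonzero.

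Part (1) holds for any simple object with nonzero restriction to an open substack. For (2), if $ws<w$ then $\cS_w$ is pulled back, and hence so is $S_{w,\nu}$. If $ws>w$, then $S_{w,\nu}*B_s$ is perverse, by Theorem \ref{thm:St} and Proposition \ref{prop:sph}. But $\cF*B_s=\cF[1]\oplus\cF[-1]$ whenever $\cF$ is pulled back.
\end{proof}

\subsection{The direct image of a point}

\begin{definition}
Let $\cA$ be the category of perverse objects on $\cY$ all of whose simple subquotients are of the form $S_{w,\nu}$. Such an object has finite length on each quasi-compact open substack, but need not have finite length on $\cY$.
\end{definition}

The restriction of $\cF*Z$ to a quasi-compact open substack depends only on the restriction of $\cF$ to a larger one. So by \eqref{eq:action}, the functor $-*Z$ preserves $\cA$ and is exact on it.

Let $\delta$ be the skyscraper at the base point of $X$. By Proposition \ref{prop:res}, we have $\delta=j^*S_{e,\check\rho}$. Since $j$ is affine, $\nabla=j_*\delta$ is perverse.

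\begin{proposition}\label{prop:nabla}
The object $\nabla$ lies in $\cA$.
\end{proposition}
\begin{proof}
Let $\mathsf K$ be the group of locally finite formal sums of simple perverse objects on $\cY$. Let $\mathsf K_\cA$ be the subgroup of sums of the $S_{w,\nu}$. Both are right $\Waf$-modules. As $\nabla$ is perverse, it suffices to show that $[\nabla]\in\mathsf K_\cA$.

\emph{Step 1: an element that kills $\mathsf K/\mathsf K_\cA$.}
The element $\epsilon=\sum_{y\in W}(-1)^{\ell(y)}y$ acts as $\pm\pi^*\pi_*$. By Lemma \ref{lem:orbits}, its image consists of sums of the $S_{w_0,\nu}$. So $\mathsf K/\mathsf K_\cA$ is killed by the two-sided ideal generated by $\epsilon$.

Fix a regular dominant $\kappa\in Q$. The operators $D_y(h)=t^\kappa h-ht^{y^{-1}\kappa}$, for $y\in W$, commute and preserve this ideal. Moreover, $D_y$ kills $y\,\Z[Q]$. Hence the ideal contains
\[\Big(\prod_{y\neq e}D_y\Big)(\epsilon)=\prod_{y\neq e}(t^\kappa-t^{y^{-1}\kappa}),\]
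and so it contains $\mathfrak d=\prod_{y\neq e}(1-t^{y\kappa-\kappa})$. Therefore
\[[\nabla]\equiv[\nabla](1-\mathfrak d)^n\pmod{\mathsf K_\cA}\qquad\text{for all }n.\]
Note that $(1-\mathfrak d)^n$ is a combination of elements $t^{-\beta}$ with $\beta\in Q_+$ of height at least $n$.

\emph{Step 2: the classes $[\nabla]t^{-\beta}$ tend to zero.}
For any dominant $\kappa\in Q$, consider the point $t^{-\kappa}I\in\Fl$. Its stabilizer in $K^-$ is generated by the root subgroups for $\g_\alpha t^n$ with $\alpha>0$ and $-\langle\alpha,\kappa\rangle\leq n<0$. The character $\psi$ vanishes on it. Let $\nabla_\kappa$ be the $*$-extension of the perverse object $e^\psi$ on this orbit.

The stabilizer acts simply transitively on $t^{-\kappa}It^\kappa I/I=t^{-\kappa}N[[t]]t^\kappa I/I$. So multiplication gives an isomorphism
\[K^-t^{-\kappa}I\times^IIt^\kappa I/I\;\cong\;K^-I/I .\]
Thus $\nabla_\kappa*j_{t^\kappa*}=\nabla$, and $[\nabla_\kappa]=[\nabla]t^{-\kappa}$.

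Given $\beta\in Q_+$, choose a dominant $\kappa\in Q$ with $\beta+\kappa$ dominant. Then $[\nabla]t^{-\beta}$ is the class of $\nabla_{\beta+\kappa}*j_{t^\kappa*}$. This is a direct image from a space that maps into $K^-N(F)t^{-\beta}I/I$. By \eqref{eq:HN}, a given quasi-compact open substack meets this set for only finitely many $\beta\in Q_+$.

So on any quasi-compact open substack, $[\nabla](1-\mathfrak d)^n$ vanishes for large $n$. By Step 1, no simple object other than the $S_{w,\nu}$ occurs in $[\nabla]$.
\end{proof}

\section{Gelfand--Tsetlin modules}

\subsection{Localization on the flag variety}
Let $P_1,\dots,P_r$ be homogeneous generators of $\C[\g]^G$, with $P_r$ of degree equal to the Coxeter number $\mathsf h$. By \cite{Ryb1,FFTL}, the algebra $A_\mu$ is generated by the center of $U$ and by elements $a_1,\dots,a_d$ whose symbols are the derivatives $\partial_\mu^kP_i$ for $1\leq k<\deg P_i$. We number them so that $a_d$ has symbol $\partial_\mu P_r$.

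Fix an integral maximal ideal $\m$. After subtracting constants, we may assume that all $a_i$ lie in $\m$.

For any integral weight $\eta$, let $\mathcal L_\eta$ be the line bundle on $X$ whose fiber at the base point has weight $\eta+2\rho$. Put $\cP_\eta=\mathcal D_X\otimes\mathcal L_\eta^{-1}$. It carries a right action of $U$, and it corepresents the functor
\[\Gamma_\eta(\cF)=\Gamma(X,\mathcal L_\eta\otimes\cF).\]
We have $\Gamma_\eta(\delta)=\Delta(\eta)$.

Suppose that $\eta+\rho$ is antidominant. Then by Beilinson--Bernstein theory \cite{BB}, the functor $\Gamma_\eta$ is exact, and $\Gamma_\eta(\cP_\eta)$ is the central quotient of $U$. It kills exactly those simple objects that are pulled back along $\pi_s$ for some simple $s$ fixing $\eta$. It sends the other simple objects to pairwise non-isomorphic simple modules.

\begin{definition}
Let $\cN_\eta$ be the Koszul complex of $a_1,\dots,a_d$ acting on $\cP_\eta$. A simple holonomic D-module on $X$ is \textbf{nondegenerate} if it is not pulled back along any $\pi_s$.
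\end{definition}

\begin{lemma}\label{lem:upper}
The complex $\cN_\eta$ is a holonomic module in degree $0$. It has at most $|\Pi(\check\rho)|$ nondegenerate composition factors, counted with multiplicity.
\end{lemma}
\begin{proof}
The symbols of the $a_i$ cut out the scheme $\widetilde{\mathsf N}\subset T^*X$ studied in the appendix. By Lemma \ref{lem:nil}, it has dimension $d$. So the symbols form a regular sequence, and $\cN_\eta$ is a holonomic module with characteristic cycle $[\widetilde{\mathsf N}]$.

Let $\cF$ be a nondegenerate composition factor. The annihilator of $\Gamma(X,\cF)$ has empty $\tau$-invariant, so it is a minimal primitive ideal. Hence $\Gamma(X,\cF)$ has Gelfand--Kirillov dimension at least $d$; see \cite[Ch.~5, 10]{Jan}. Its associated variety is the image in $\g$ of the characteristic variety of $\cF$ \cite{BoB}. So this characteristic variety contains a component of $\widetilde{\mathsf N}$ with $d$-dimensional image. By Lemma \ref{lem:nil}, there are at most $|\Pi(\check\rho)|$ such components, and each has multiplicity one.
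\end{proof}

\begin{lemma}\label{lem:Winv}
The class $[\cN_\eta]$ in the Grothendieck group of holonomic D-modules on $X$ is fixed by $W$.
\end{lemma}
\begin{proof}
It suffices to show that $[\pi_{s*}\cN_\eta]=0$ for each simple $s\in W$. Let $\mathfrak p_s$ be the minimal parabolic subalgebra for $s$, and let $X^s$ be the target of $\pi_s$.

We first claim that $\partial_\mu P_r$ vanishes on the nilradical of every conjugate of $\mathfrak p_s$. Restricted to $\mathfrak n$, the gradient of $P_r$ is a $T$-equivariant polynomial map $\mathfrak n\to\g$, homogeneous of degree $\mathsf h-1$. A sum of $\mathsf h-1$ positive roots is a weight of $\g$ only if all the summands are simple and the sum is the highest root. Every simple root occurs in the highest root. So the gradient vanishes on the nilradical of $\mathfrak p_s$, and by equivariance on its conjugates.

Let $\cN'$ be the Koszul complex of $a_1,\dots,a_{d-1}$ on $\cP_\eta$. By Kashiwara's estimate for proper direct images, the characteristic variety of the coherent complex $\pi_{s*}\cN'$ lies in the locus in $T^*X^s$ where the first $d-1$ symbols vanish. By the claim, the last symbol vanishes there too. So a $\mathbb P^1$-bundle over this locus lies in $\widetilde{\mathsf N}$, and the locus has dimension at most $d-1=\dim X^s$.

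Thus $\pi_{s*}\cN'$ is holonomic. The complex $\pi_{s*}\cN_\eta$ is the cone of its endomorphism $a_d$, and so has class zero.
\end{proof}

\subsection{Extension to the stack of bundles}
Let $\Waf$ act on weights through the dot action of its quotient $W$. For a real affine root $\alpha$, let $\bar\alpha$ be its finite part.

\begin{lemma}\label{lem:ext}
There are complexes $\cM_\eta$ of twisted D-modules on $\cY$, concentrated in degrees $\leq0$, with the following properties.
\begin{enumerate}
\item We have $j^*\cM_\eta\cong\cN_\eta$.
\item If $s\in\Waf$ is simple with root $\alpha$, and $\langle\eta+\rho,\bar\alpha^\vee\rangle\geq0$, then $\cM_\eta*j_{s!}\cong\cM_{s\cdot\eta}$.
\item If $\eta+\rho$ is dominant, then $\cM_\eta*J_\kappa\cong\cM_\eta$ for all $\kappa\in Q$.
\end{enumerate}
\end{lemma}
We do not need to know that $\cM_\eta$ is holonomic.

\begin{proof}
Let $\hat\g$ be the affine Lie algebra at the critical level. Let $\mathfrak Z$ be the center of its completed enveloping algebra, and let $\mathbb M_\lambda$ be its Verma modules. We use the localization functor $\Loc$ of \cite[\S7]{BD}, with the module induced from $\psi$ inserted at $\infty$ as in \cite{FFTL}. Here we pass to the simply connected cover of $G$, which does not change $\cY$, and remove the critical twist by a power of the determinant line bundle.

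The functor $\Loc$ goes from complexes of $I$-equivariant $\hat\g$-modules to twisted D-modules on $\cY$, and it is right t-exact. Its $\mathcal O$-module fiber at $g$ is given by the derived coinvariants for $(\Ad g^{-1}\operatorname{Lie}K^-,\psi)$. It intertwines left convolution by $j_{s!}$ with right convolution by $j_{s!}$ \cite[\S7]{BD}.

The module $\mathbb M_\lambda$ is free over $U(\operatorname{Lie}K^-)$, with coinvariants $\Delta(\lambda)$. Hence $j^*\Loc(\mathbb M_{-\eta-2\rho})=\cP_\eta$. By the construction of $A_\mu$ in \cite{FFTL}, the center acts on these coinvariants through a surjection $\mathfrak Z\to A_\mu$ that does not depend on $\lambda$.

This left action and the right action on $\cP_\eta$ differ by the principal anti-automorphism of $U$, which preserves $A_\mu$. To see this, note that $A_{-\mu}=A_\mu$, and that $A_\mu$ is generated by evaluations of the Feigin--Frenkel subalgebra of $U(t^{-1}\g[t^{-1}])$. That subalgebra is the centralizer of a quadratic element fixed by the anti-automorphism \cite{Ryb2}.

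So we can choose $z_1,\dots,z_d\in\mathfrak Z$ that act on every $\cP_\eta$ as $a_1,\dots,a_d$. Let $\cM_\eta$ be the localization of the Koszul complex of the $z_i$ on $\mathbb M_{-\eta-2\rho}$. This gives (1).

For (2), the module $\mathbb M_\lambda$ is induced from a Verma module for the Levi factor of the minimal parahoric of $s$. Convolution with $j_{s!}$ commutes with this induction. At the critical level, the shifted highest weight pairs with $\alpha^\vee$ to give $\langle\lambda+\rho,\bar\alpha^\vee\rangle$. So the computation for $\mathfrak{sl}_2$ gives
\[j_{s!}*\mathbb M_\lambda\cong\mathbb M_{s\cdot\lambda}\qquad\text{if }\langle\lambda+\rho,\bar\alpha^\vee\rangle\leq0;\]
see \cite[\S13]{FG}. Convolution commutes with $\mathfrak Z$, because the loop group fixes $\mathfrak Z$. It takes each term of the Koszul complex to a module in degree $0$, so it can be applied termwise. Taking $\lambda=-\eta-2\rho$ gives (2).

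For (3), it suffices to treat dominant $\kappa$. Take a reduced expression $t^\kappa=s_1\cdots s_m$, with simple roots $\alpha_1,\dots,\alpha_m$. The roots $s_1\cdots s_{k-1}\alpha_k$ are the positive roots that $t^{-\kappa}$ makes negative. All of them have positive finite part. So (2) applies at each of the $m$ steps. Since translations act trivially on weights, we end at $\cM_\eta$.
\end{proof}

The next proposition is the key step. Let $\eta^+$ be the weight with $\eta^++\rho$ dominant such that $\Delta(\eta^+)$ has the central character of $\m$.

\begin{proposition}\label{prop:lower}
For every $\nu\in\Pi(\check\rho)$, the simple module $j^*S_{e,\nu}$ is a composition factor of $\cN_{\eta^+}$.
\end{proposition}
\begin{proof}
Put $\cM=\cM_{\eta^+}$. A map from $\cM$ to a perverse object factors through $H^0\cM$. Call $\nu\in\check\rho+Q$ \emph{attained} if $H^0\cM$ has a quotient $\cQ\in\cA$ with $S_{e,\nu}$ as a subquotient. We show that every $\nu$ is attained. The proposition then follows by restricting to $X$.

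Every Verma module with the central character of $\m$ embeds in $\Delta(\eta^+)=\Gamma_{\eta^+}(\delta)$. So $\m$ kills a nonzero vector in $\Delta(\eta^+)$. This vector gives a nonzero map $\cN_{\eta^+}\to\delta$, and hence a map $\cM\to\nabla$. Its image lies in $\cA$ by Proposition \ref{prop:nabla}, and restricts to $\delta$ on $X$. So $\check\rho$ is attained.

Suppose that $\nu$ is attained, by the quotient $\cQ$, and let $\alpha^\vee$ be any coroot. By \eqref{eq:action} and exactness, the object $\cQ*Z\in\cA$ has $S=S_{e,\nu-\alpha^\vee}$ as a subquotient. Choose a quotient of $\cQ*Z$ that contains $S$, and divide it by a maximal subobject meeting $S$ trivially. We obtain a quotient $\cQ'\in\cA$ of $\cQ*Z$ in which every nonzero subobject contains $S$.

By (Z1), the quotient map gives a nonzero map of perverse objects $\cQ\to\cQ'*Z$. Since $H^0\cM\to\cQ$ is surjective, it follows that $\Hom(\cM,\cQ'*Z)\neq0$. By (Z3), there is a $\kappa$ with $\Hom(\cM,\cQ'*J_\kappa)\neq0$. By Lemma \ref{lem:ext}(3),
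\[\Hom(\cM,\cQ')=\Hom(\cM*J_\kappa,\cQ'*J_\kappa)=\Hom(\cM,\cQ'*J_\kappa)\neq0 .\]
The image of a nonzero map $H^0\cM\to\cQ'$ lies in $\cA$ and contains $S$. So $\nu-\alpha^\vee$ is attained. As the coroots generate $Q$, every $\nu$ is attained.
\end{proof}

\subsection{Composition series}

\begin{theorem}\label{thm:class}
For every $\eta\in W\cdot\eta^+$, we have
\[[\cN_\eta]=\sum_{w\in W}\ \sum_{\nu\in\Pi(\lambda_w)}m_w\,[j^*S_{w,\nu}].\]
All $m_w$ are positive integers, and $m_e=1$.
\end{theorem}
\begin{proof}
Convolution with $j_{s!}$ commutes with $j^*$ for $s\in W$. By Lemmas \ref{lem:ext}(2) and \ref{lem:Winv}, the class $\xi=[\cN_\eta]$ is therefore the same for all $\eta\in W\cdot\eta^+$, and $\xi\sigma=|W|\xi$.

By Proposition \ref{prop:res}, the $j^*S_{e,\nu}$ with $\nu\in\Pi(\check\rho)$ are distinct and nondegenerate. They all occur in $\xi$ by Proposition \ref{prop:lower}. By Lemma \ref{lem:upper}, each occurs exactly once, and no other nondegenerate module occurs.

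If $\cF$ is pulled back along $\pi_s$, then $[\cF]s=-[\cF]$, and so $[\cF]\sigma=0$. Hence
\begin{equation}\label{eq:xi}
|W|\,\xi=\xi\sigma=\sum_{\nu\in\check\rho+Q}[j^*S_{e,\nu}]\,\sigma ,
\end{equation}
where the terms with $\nu\notin\Pi(\check\rho)$ are zero. Now apply \eqref{eq:action}. Since $\nu$ runs over a whole coset of $Q$, the coefficient of $[j^*S_{w,\nu'}]$ on the right is $\sum_\kappa r^\kappa_{e,w}(\sigma)=|W|m_w$. This proves the formula. It also shows that the $m_w$ are integers and that $m_e=1$.

For positivity, we use that the action of $W$ by intertwining functors agrees with coherent continuation \cite{BB}. Thus $\sigma$ is the class of translation to the most singular central character and back, and every term in \eqref{eq:xi} is effective. The term with $\nu=\check\rho$ is $[\delta]\sigma=\sum_y[j_{y!}]$. It contains $\IC(X_w)=j^*S_{w,\lambda_w}$, so $m_w>0$.
\end{proof}

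Now let $\eta=w_0\cdot\eta^+$, and define
\[L_{w,\nu}=\Gamma_\eta(j^*S_{w,\nu}).\]
By Proposition \ref{prop:res}, this module is nonzero exactly for the pairs in Theorem \ref{A}. For those pairs, the modules are simple and pairwise non-isomorphic, and $L_{w,\lambda_w}=\Gamma_\eta(\IC(X_w))=L(w\cdot\eta)$.

Since $\Gamma_\eta$ is exact, we have $\Gamma_\eta(\cN_\eta)=M_\m$. So Theorem \ref{thm:class} gives the composition series of $M_\m$. Integral ideals exist for every integral central character, because a highest weight vector is an eigenvector. Finally, a simple module with a nonzero vector killed by $\m$ is a quotient of $M_\m$. This proves Theorems \ref{A} and \ref{B}.

\subsection{Translation functors}

\begin{proof}[Proof of Theorem \ref{C}]
Projective functors act on the Grothendieck group by coherent continuation. So the formula is the restriction of \eqref{eq:action} to $X$, and it implies that the category is stable.

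Let $\theta$ be a projective functor with right adjoint $\theta'$, and let $L$ be simple. If $\theta L\neq0$, the unit $L\to\theta'\theta L$ is injective. So $\theta L\neq0$ exactly when $[\theta'\theta L:L]>0$. For $L=L_{w,\nu}$, this multiplicity is $r^0_{w,w}(h)$, where $h$ is the class of $\theta'\theta$. It does not depend on $\nu$. Hence $L_{w,\nu}$ and $L(w\cdot\eta)$ are killed by the same projective functors.

The module $U/\operatorname{Ann}L$ surjects onto $L$ and embeds in a product of copies of $L$. So whether $\theta$ kills $L$ depends only on $\operatorname{Ann}L$. By Duflo's theorem, $\operatorname{Ann}L_{w,\nu}$ is the annihilator of a simple highest weight module. Two simple highest weight modules with this central character that are killed by the same projective functors have the same annihilator \cite{Vog}. The last claim follows.
\end{proof}

\begin{example}
For $\mathfrak{sl}_2$ we have $A_\mu=\C[\text{Cartan element},\text{Casimir}]$. For regular $\eta$, the three simple objects are a finite-dimensional module and two simple Verma modules, one for each Borel subalgebra containing $\mathfrak t$. Each occurs once in $M_\m$.

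For $\mathfrak{sl}_3$ and regular $\eta$, nineteen of the twenty pairs have $\nu\in W\lambda_w$. By Proposition \ref{prop:res}(3), these give highest weight modules for the six Borel subalgebras containing $\mathfrak t$. The remaining pair is $(e,0)$. Here $S_{e,0}=S_{w_0,0}*B_{s_0}$, and its restriction to $X$ is the constant sheaf on the Hessenberg surface
\[\{gB\mid(\mu,\Ad g\,e_{\max})=0\},\]
where $e_{\max}$ is a highest root vector. Formula \eqref{eq:xi} gives $m_w=2$ for $w=s_1,s_2,w_0$, and $m_w=1$ otherwise. So $M_\m$ has length $27$.
\end{example}

\begin{remark}
By \cite{ABG}, the module $\mathsf M$ is the Grothendieck group of the extended principal block of the quantum group of $\check\g$ at a large odd root of unity. The $[\cS_w]$ correspond to the restricted simple modules, and $[\cS_e]\sigma$ corresponds to the Steinberg module translated off the wall. On the small quantum group, the latter is filtered by $|W|$ baby Verma modules with the same composition factors. So the $m_w$ are the composition multiplicities of a regular baby Verma module. We have not used this interpretation.
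\end{remark}

\appendix
\section{The components of the nilfiber}

Let
\[\mathsf N=\{x\in\g\mid P(x+t\mu)=P(t\mu)\text{ for all }P\in\C[\g]^G\text{ and }t\in\C\}.\]
This is the zero set of the symbols of the generators of $A_\mu$, and it consists of nilpotent elements. Let $\widetilde{\mathsf N}\subset T^*X$ be the subscheme defined by the $\partial_\mu^kP_i$ with $1\leq k<\deg P_i$. Its points are the pairs $(x,\mathfrak b)$ with $x\in\mathsf N$ and $\mathfrak b$ a Borel subalgebra containing $x$. The dimension of $\mathsf N$ is known \cite{Mor}. We deduce what we need from the theory of affine Springer fibers.

\begin{lemma}\label{lem:nil}
The scheme $\widetilde{\mathsf N}$ has pure dimension $d$. At most $|\Pi(\check\rho)|$ of its components have $d$-dimensional image in $\g$, and it is generically reduced along each of them.
\end{lemma}
\begin{proof}
Let $\Gr_u$ and $\Fl_u$ be the affine Springer fibers of $u=t\mu$. If $\gamma\in K^-$ and $\gamma K\in\Gr_u$, then $\Ad(\gamma^{-1})u=t\mu+x$ with $x\in\mathsf N$.

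Every $x\in\mathsf N$ arises in this way. Indeed, $t^{-1}\mapsto\mu+t^{-1}x$ is a map from $\mathbb A^1$ to the orbit $G\cdot\mu\cong G/T$. It lifts to $G$, because $T$-torsors on $\mathbb A^1$ are trivial.

So $\mathsf N$ is the image of the open subset $\Gr_u\cap(K^-K/K)$ of $\Gr_u$. Likewise, $\widetilde{\mathsf N}$ is the image of an open subset of $\Fl_u$. We have $\dim\Fl_u=d$ by \cite{KL}. As $\widetilde{\mathsf N}$ is cut out by $d$ equations in $T^*X$, it has pure dimension $d$.

Springer fibers over non-regular elements have positive dimension. So a component with $d$-dimensional image meets the regular nilpotent orbit $\mathbb O$, over which $T^*X\to\g$ is an embedding.

If $x\in\mathsf N\cap\mathbb O$, then $x+t\mu$ is conjugate to $t\mu$ for $t\neq0$. So every nonzero element of the span of $x$ and $\mu$ is regular. By Bolsinov's criterion \cite{Bol}, the differentials of the $\partial^k_\mu P_i$ for $0\leq k<\deg P_i$ are then independent at $x$. Hence $\widetilde{\mathsf N}$ is smooth over $\mathbb O$.

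It remains to count the components of $\mathsf N\cap\mathbb O$. This set is the image of $\Gr_u^{\mathrm{reg}}\cap(K^-K/K)$, where $\Gr_u^{\mathrm{reg}}$ is the regular locus. The regular locus is a single $T(F)$-orbit \cite{Bez}. So its components are $T[[t]]$-orbits, and the lattice $\Lambda$ permutes them transitively.

For $y\in W$ and $z\in\Gr$, define $H_y(z)\in\Lambda$ by $z\in yN(F)y^{-1}t^{H_y(z)}K/K$. Every root has valuation $1$ on $u$. So by the main theorem of \cite{GKM}, a regular point satisfies $H_y(z)-H_{ys_i}(z)=y\alpha_i^\vee$ for all $y$ and $i$. Therefore
\[H_y(z)=c(z)+y\check\rho\]
for some $c(z)\in\Lambda$ that does not depend on $y$. The function $c$ is constant on $T[[t]]$-orbits, and $c(t^\kappa z)=c(z)+\kappa$. So it distinguishes the components of $\Gr_u^{\mathrm{reg}}$.

Now let $z$ also lie in $K^-K/K$. Apply \eqref{eq:HN} with $\nu=0$ to each Borel subgroup containing $T$. This gives $y^{-1}H_y(z)\in Q_+$, that is,
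\[\check\rho-y^{-1}(-c(z))\in Q_+\qquad\text{for all }y\in W.\]
Thus $-c(z)\in\Pi(\check\rho)$. So at most $|\Pi(\check\rho)|$ components of $\Gr_u^{\mathrm{reg}}$ meet $K^-K/K$, which proves the bound.
\end{proof}

\end{document}
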